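\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[General power ideals]{General power ideals and an Alexander--Hirschowitz theorem for all multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{13D40; 14C20; 14N07; 41A05}

\begin{abstract}
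We study ideals generated by powers of general linear forms or, equivalently, hypersurfaces with prescribed multiplicities at general points of projective space. Alexander and Hirschowitz proved that general double points impose the expected number of conditions on forms of degree at least three, with finitely many exceptions.

We prove a theorem of this kind for every multiplicity. For each $m$, general points of multiplicities at most $m$ impose the expected number of conditions on forms of degree $d \geq 2m$, with only finitely many exceptions over all dimensions, degrees and numbers of points. The statement is false for $d = 2m-2$. We also show that there are no exceptions, in any dimension, when $d \geq 400m^{15}$.

It follows that the Fr\"oberg--Iarrobino conjecture on $k$th powers of general linear forms holds through degree $2k-2$, for any number of forms, once the number of variables is large.
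\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a complex vector space of dimension $n$, and let $S=\C[V]$ be its symmetric algebra. The basic question about a \emph{power ideal} $I=\langle h_1^{k_1},\ldots,h_r^{k_r}\rangle$, where $h_i \in V$, is to find the Hilbert series of $S/I$. Ardila and Postnikov \cite{AP} answered it for a family of very special configurations, which come from hyperplane arrangements. We consider the opposite case, where the $h_i$ are general. If the generators have no relations in degree $d$ beyond those forced by a dimension count, then
\begin{equation}\label{eq:expected}
\dim (S/I)_d = \max\Big(0,\ \dim S_d - \sum_{i=1}^r \dim S_{d-k_i}\Big).
\end{equation}
By a theorem of Emsalem and Iarrobino \cite{EI}, the left side is also the dimension of the space of forms of degree $d$ with multiplicity at least $m_i=d-k_i+1$ at each point $h_i \in \P V$. These spaces are the graded pieces of a Cox--Nagata ring \cite{SX}.

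The validity of \eqref{eq:expected} has been approached from several directions:

\begin{itemize}
\item (Fr\"oberg \cite{Fr}, Iarrobino \cite{Ia}, Chandler \cite{Ch})
The Fr\"oberg--Iarrobino conjecture says that, apart from a few values of $r$, the $k$th powers of $r$ general linear forms have the Hilbert series that Fr\"oberg predicted for general forms of degree $k$. In degrees $d<2k$ the prediction is \eqref{eq:expected}. Boij and Lundqvist \cite{BL} recently showed that the full conjecture fails for all large $n$, so one must ask in which degrees it holds.

\item (Alexander--Hirschowitz \cite{AH95})
If all $m_i=2$ and $d \geq 3$, then \eqref{eq:expected} holds with exactly four exceptions. To our knowledge, no comparable statement covering all dimensions was known for any multiplicity $m \geq 3$.

\item (Alexander--Hirschowitz \cite{AH00}, Ballico--Brambilla--Caruso--Sala \cite{BBCS}, Dumnicki--Jarnicki \cite{DJ}, Ro\'e \cite{Ro})
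If all $m_i \leq m$, then \eqref{eq:expected} holds for $d$ large in terms of both $m$ and $n$. For equal multiplicities the problem is solved in $\P^3$ when $m \leq 5$, and in $\P^2$ when $m \leq 42$ or $r \geq 4m^2$.

\item (Nenashev \cite{Ne}, Blomenhofer--Casarotti \cite{BC})
For equal multiplicities $m$, the irreducibility of $S_d$ under $\GL(V)$ implies \eqref{eq:expected} unless $r$ is within about $\dim S_{m-1}$ of the critical value $\dim S_d/\dim S_{m-1}$.

\item (Boij--Dannetun--Lundqvist \cite{BDL})
For general forms of degree $k$, rather than powers of linear forms, Fr\"oberg's prediction holds through degree $2k-1$ when $n$ is large in terms of $k$.

\item (OpenAI \cite{OA1, OA2})
Nagata's conjecture has now been proved, as has its analogue for many points in higher dimension. These results describe the leading behavior of \eqref{eq:expected} when the multiplicities grow and $n$ and $r$ are fixed.
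\end{itemize}

Our main result is that \emph{for every $m$, formula \eqref{eq:expected} holds whenever all $m_i \leq m$ and $d \geq 2m$, with finitely many exceptions in all}. For $m \leq d \leq 2m-2$ it fails for every $n \geq 3$. Thus the range of degrees is optimal except for the single value $d=2m-1$, which we do not settle.

Section \ref{sec:ideals} states the results precisely. In Section \ref{sec:translates} we give a criterion for general translates of subspaces to span an irreducible representation, with no room to spare, when the subspaces come in many sizes. In Section \ref{sec:layers} we cut $S_d$ into irreducible layers and break a fat point into pieces of many sizes, which lie in different layers. Section \ref{sec:many} distributes these pieces so as to fill every layer exactly, and shows that there are no exceptions when $n$ is large. Section \ref{sec:degree} shows that there are none when $d \geq 400m^{15}$. In Section \ref{sec:hilbert} we return to Hilbert series, and in Section \ref{sec:future} we list some open problems.

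\section{Power ideals and fat points}\label{sec:ideals}

Fix a degree $d$. For $0 \neq h \in V$ and $0 \leq f \leq d$, let
\[
W(h,f)=h^{d-f}S_f \subseteq S_d, \qquad N_f=\dim W(h,f)=\binom{n+f-1}{f}.
\]
The orthogonal complement of $W(h,f)$ in $\C[V^*]_d$ consists of the forms with multiplicity at least $f+1$ at $h$; see \cite{EI} or \cite[Section 2]{AP}. We call $W(h,f)$ a \emph{point of order $f$}.

\begin{definition}
The system $(n,d;m_1,\ldots,m_r)$, where $1 \leq m_i \leq d$, is \emph{nonspecial} if
\[
\dim \sum_{i=1}^r W(h_i,m_i-1)=\min\Big(\dim S_d,\ \sum_{i=1}^r N_{m_i-1}\Big)
\]
for general $h_1,\ldots,h_r \in V$. Otherwise it is \emph{special}.
\end{definition}

So a system is nonspecial if and only if \eqref{eq:expected} holds for $k_i=d-m_i+1$.

\begin{example}
Suppose $m \leq d \leq 2m-2$ and let $k=d-m+1$. Then $2k \leq d$, so $W(h_1,m-1)$ and $W(h_2,m-1)$ both contain $h_1^kh_2^kS_{d-2k}$. For $n \geq 3$ they do not span $S_d$. Hence $(n,d;m,m)$ is special for every $n \geq 3$.
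\end{example}

We will prove the following two theorems.

\begin{theorem}\label{th:many}
For every $m$ there is a number $n_0(m)$ such that $(n,d;m_1,\ldots,m_r)$ is nonspecial whenever $n \geq n_0(m)$, $d \geq 2m$, and all $m_i \leq m$.
\end{theorem}

\begin{theorem}\label{th:degree}
For every $n$, the system $(n,d;m_1,\ldots,m_r)$ is nonspecial whenever $d \geq 400m^{15}$ and all $m_i \leq m$.
\end{theorem}

\begin{corollary}\label{cor:finite}
For every $m$, there are only finitely many special systems $(n,d;m_1,\ldots,m_r)$ with $d \geq 2m$ and all $m_i \leq m$.
\end{corollary}

\begin{proof}
The two theorems bound $n$ and $d$. The $d$th powers of linear forms span $S_d$, so a special system has $r<\dim S_d$.
\end{proof}

Both theorems are clear for $m=1$. From now on we assume $m \geq 2$ and write
\[
e=m-1.
\]
The \emph{volume} of a family of subspaces is the sum of their dimensions. The family is \emph{independent} if its sum is direct.

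\begin{lemma}\label{lemma:reduce}
Fix $n$ and $d$. Suppose that every family of general points of orders at most $e$, whose volume is $\dim S_d+x$ with $0 \leq x<N_e$, spans $S_d$. Then every system $(n,d;m_1,\ldots,m_r)$ with all $m_i \leq m$ is nonspecial.
\end{lemma}

\begin{proof}
A family of larger volume contains such a family, so it spans. To a family of smaller volume we may add points of order $0$ until the volume equals $\dim S_d$. The enlarged family spans, so it is independent.
\end{proof}

\section{General translates of subspaces}\label{sec:translates}

In this section $M$ is an irreducible representation of a connected algebraic group $G$. We fix subspaces $X_1,\ldots,X_c$ of $M$, called \emph{types}, and a number
\[
\sigma \geq \dim X_1+\cdots+\dim X_c>0.
\]
The next lemma adapts the argument of Nenashev \cite{Ne} and Blomenhofer--Casarotti \cite{BC} to several types. The feature that we need is that the bound improves when the test space $X$ is small.

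\begin{lemma}\label{lemma:stationary}
Let $X$ be a subspace of $M$, and let $U=g_1X_{\tau_1}+\cdots+g_rX_{\tau_r}$ for general $(g_1,\ldots,g_r) \in G^r$. If $X \cap U \neq 0$, then $\codim U<\sigma\dim X$.
\end{lemma}

\begin{proof}
For $\nu \in \N^c$, let $U_\nu$ be a general sum having $\nu_\tau$ translates of $X_\tau$ for each $\tau$, and let $a(\nu)=\dim(X \cap U_\nu)$. This is a weakly increasing function of $\nu$. Write $\mathbf 1=(1,\ldots,1)$. We claim that
\[
0<a(\nu)=a(\nu+\mathbf 1) \quad\text{implies}\quad U_\nu=M.
\]

Consider the rational map $\varphi(g)=X \cap U_\nu(g)$ from a power of $G$ to a Grassmannian of $X$. Replace one entry $g_i$ of a general tuple $g$ by a general $g_i'$, and call the result $g'$. Both $\varphi(g)$ and $\varphi(g')$ lie in $X \cap (U_\nu(g)+g_i'X_{\tau_i})$, which has dimension $a(\nu)$ by hypothesis. So they are equal. Thus $\varphi$ does not depend on any of its arguments, and has a constant value $Y \neq 0$.

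We have $Y \subseteq U_\nu(g)$ for general $g$. For each $\gamma \in G$, applying this to $\gamma^{-1}g$ gives $\gamma Y \subseteq U_\nu(g)$ for general $g$. Finitely many of the spaces $\gamma Y$ span $M$, so the claim follows.

Now let $U=U_\nu$. The numbers $a(\nu+s\mathbf 1)$ lie between $1$ and $\dim X$, so $a(\nu+s\mathbf 1)=a(\nu+(s+1)\mathbf 1)$ for some $0 \leq s<\dim X$. Then $U_{\nu+s\mathbf 1}=M$, and $\codim U \leq s\sigma$.
\end{proof}

For lines we can say more. By irreducibility, a general translate of a line does not lie in a given proper subspace. So each general line raises the dimension of a sum by one, until the sum is $M$.

\begin{proposition}\label{prop:span}
Let $Y_1,\ldots,Y_r$ be general translates of types, with volume $\dim M+x$.
\begin{enumerate}
\item If $x \leq -\sigma\max_i \dim Y_i$, then they are independent.
\item If $x \geq 0$, and
\[
\sum_{j\,:\,\dim Y_j<\dim Y_i}\dim Y_j \ \geq\ \sigma\dim Y_i+x
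\]
for every $i$ with $\dim Y_i \geq 2$, then they span $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
List the subspaces in order of decreasing dimension. In the first case, $Y_1+\cdots+Y_{i-1}$ has codimension at least $\sigma\dim Y_i$ for each $i$, so it meets $Y_i$ trivially by Lemma \ref{lemma:stationary}. In the second case the same holds whenever $\dim Y_i \geq 2$. So those subspaces are independent, and there are enough lines left to complete their sum to $M$.
\end{proof}

\section{Layers and pieces}\label{sec:layers}

Points of equal order all have the same dimension, so Proposition \ref{prop:span}.2 does not apply to them directly. We first break them up by a torus degeneration in which each point moves at its own speed. This is a form of the differential Horace method \cite{AH00}, and is close to the degenerations of \'Evain \cite{Ev}, Dumnicki--Jarnicki \cite{DJ} and Draisma \cite{Dr}. For double points on Segre--Veronese varieties, Ballico \cite{Ba} has combined the Horace method with the bound of \cite{BC}.

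Write $V=A \oplus B$, with $\dim A=\alpha$ and $\dim B=\beta$. Then
\[
S_d=M_0 \oplus\cdots\oplus M_d, \qquad M_j=\Sym^{d-j}A \otimes \Sym^jB, \qquad D_j=\dim M_j.
\]
Each \emph{layer} $M_j$ is irreducible under $G=\GL(A)\times \GL(B)$.

Fix decompositions $A=\C a \oplus A'$ and $B=\C b \oplus B'$. Let $\alpha_i=\dim \Sym^iA'$ and $\beta_l=\dim \Sym^lB'$. For $l \leq j \leq d-i$, let
\[
M_j(i,l)=a^{d-j-i}\,b^{j-l}\cdot\Sym^iA'\cdot\Sym^lB' \subseteq M_j.
\]
This space has dimension $\alpha_i\beta_l$.

A \emph{cost function} is a function $\kappa$ from $\{0,\ldots,d\}$ to $\R$. For real $t>0$, let $t^\kappa$ be the linear map which multiplies $M_j$ by $t^{\kappa(j)}$.

\begin{proposition}\label{prop:limit}
Let $\kappa$ be an injective cost function. As $t \to 0$, the subspace $t^\kappa W(a+b,f)$ tends to the direct sum of the spaces $M_j(i,l)$, where $i+l \leq f$ and $j$ is one of the $f-i-l+1$ cheapest integers in $[l,d-i]$.

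If $d-c \geq f$, the same holds for the projection of $W(a+b,f)$ to $M_c \oplus\cdots\oplus M_d$, with the interval $[\max(l,c),d-i]$ in place of $[l,d-i]$. In particular, this projection has dimension $N_f$.
\end{proposition}

\begin{proof}
Let $k=d-f$. We have
\[
W(a+b,f)=\bigoplus_{i+l \leq f}\Sym^iA'\cdot\Sym^lB'\cdot(a+b)^k\,\C[a,b]_{f-i-l}.
\]
By the Vandermonde determinant, a nonzero binary form divisible by $(a+b)^k$ has at least $k+1$ terms. Hence $(a+b)^k\C[a,b]_u$ projects isomorphically onto the span of any $u+1$ of the monomials of degree $k+u$. So the summand indexed by $(i,l)$ projects isomorphically onto $\bigoplus_{j \in J}M_j(i,l)$ for every set $J \subseteq [l,d-i]$ of size $f-i-l+1$. Write the summand as the graph of a linear map on this space, where $J$ is the cheapest available set. After we apply $t^\kappa$, the linear map tends to zero.
\end{proof}

The limit is a direct sum of subspaces of the layers. We call the nonzero ones its \emph{pieces}. The \emph{order} of a piece is the largest value of $i+l$ among its summands $M_j(i,l)$. A piece of order $0$ is a line.

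We will use Proposition \ref{prop:limit} as follows. Replacing $a+b$ by $a+t^sb$ adds the linear function $sj$ to the cost. So we may apply one map $t^\psi$ to a whole family of points, and give each point a cost function $\psi(j)+sj$ with its own slope $s$. We may also move each point by its own element of $G$, which moves its pieces by that element. By semicontinuity, the sum of the limits has dimension at most that of a sum of general points of the same orders. In particular, \emph{if general translates of the pieces span each layer, then general points span $S_d$}. The pieces of one point are moved by the same element of $G$, but this does no harm: each layer imposes an open condition, and finitely many nonempty open subsets of $G^r$ intersect.

\begin{example}
Take $f=1$ and $d=4$. The table gives the dimensions of the pieces of a double point for three cost functions.
\[
\begin{array}{c|ccccc}
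\text{layers, cheapest first} & M_0 & M_1 & M_2 & M_3 & M_4\\ \hline
0,1,2,3,4 & \alpha & \beta & 0 & 0 & 0\\
1,0,2,3,4 & 1 & n-1 & 0 & 0 & 0\\
1,2,0,3,4 & 0 & n-1 & 1 & 0 & 0
\end{array}
\]
The first change moves $\alpha-1$ dimensions from one layer to another. The second moves exactly one.
\end{example}

\section{Fat points in many variables}\label{sec:many}

In this section we prove Theorem \ref{th:many}. Throughout, $m$ is fixed, $d \geq 2m=2e+2$, and $n$ is large. The constants in $O$, $\Omega$ and $\Theta$ depend only on $m$, and all estimates are uniform in $d$.

\subsection{Choosing the layers}

\begin{lemma}\label{lemma:alpha}
For large $n$ there is an integer $\alpha=n/2+O(\sqrt n)$ such that $\alpha_1,\ldots,\alpha_e$ are all coprime to $n-2$.
\end{lemma}

\begin{proof}
Put $\alpha=2+e!\,s$. Then
\[
\alpha_i=\binom{\alpha-2+i}{i}=\prod_{u=1}^i\Big(1+\frac{e!}{u}\,s\Big).
\]
Each prime $p$ dividing $n-2$ forbids $\omega_p \leq \min(e,p-1)$ residues of $s$ modulo $p$, since the residue $0$ is allowed. Suppose there are $\nu$ such primes. By inclusion--exclusion, any $L$ consecutive integers include at least
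\[
L\prod_p\Big(1-\frac{\omega_p}{p}\Big)-\prod_p(1+\omega_p) \ \geq\ Lm^{-\nu}-m^\nu
\]
allowed values of $s$. Since $\nu! \leq n$, we have $m^\nu=n^{o(1)}$. So $L=\lceil\sqrt n\,\rceil$ suffices.
\end{proof}

Fix such an $\alpha$, and let $\beta=n-\alpha$. Our estimates only use that $\alpha,\beta=n/2+O(\sqrt n)$. So each has a mirror image, obtained by exchanging $A$ with $B$ and $j$ with $d-j$.

\begin{lemma}\label{lemma:sizes}
The dimensions of the layers have the following properties.
\begin{enumerate}
\item $D_j=\Omega(d^3n^{2e+2})$ for all $j$.
\item $D_{j+1}/D_j \leq n$ for all $j<d$, and $D_{j+1}/D_j=\Omega(1)$ for $j<d/2+e$.
\item $D_{j+1}/D_j \geq (2-o(1))\,\frac{e-j}{j+1}$ for $j<e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma=\min(\alpha,\beta)$. Then $D_j \geq \dim\Sym^d\C^\gamma=\prod_{i=1}^d(1+\frac{\gamma-1}{i})$. The first $2e+2$ factors contribute $\Omega(n^{2e+2})$. The others contribute at least $\prod_{i=2e+3}^d(1+3/i)=\Omega(d^3)$.

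Next, we have
\[
\frac{D_{j+1}}{D_j}=\frac{1+(\beta-1)/(j+1)}{1+(\alpha-1)/(d-j)}.
\]
This is at most $\beta$. It is $\Omega(1)$ for $j<d/2+e$, since then $\frac{d-j}{j+1} \geq \frac1{2e+2}$. Finally, it increases with $d$, and for $d=2e+2$ it tends to $\frac{2e+2-j}{j+1}$ as $n \to \infty$. This gives the third statement.
\end{proof}

\subsection{Chambers and walls}

Let $\psi(j)=j^2+\delta_j$, where the $\delta_j$ are generic real numbers with $|\delta_j|<1/4$. A point at \emph{position} $v \in \R$ receives the cost function
\[
\kappa_v(j)=\psi(j)-2vj=(j-v)^2+\delta_j-v^2.
\]
This function is strictly convex. Two layers $j<j'$ have the same cost at exactly one position, their \emph{wall}, and different pairs have different walls. The walls cut $\R$ into at most $d^2$ open intervals, called \emph{chambers}.

For $v$ in a chamber, the \emph{profile} $\pi^f(v) \in \N^{d+1}$ lists the dimensions of the pieces of a point of order $f \leq e$ at position $v$. Its entries add up to $N_f$. A piece of order $q$ has dimension $\Theta(n^q)$. Let $\eps_0,\ldots,\eps_d$ be the standard basis of $\Z^{d+1}$.

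\begin{lemma}\label{lemma:chambers}
Let $1 \leq f \leq e$.
\begin{enumerate}
\item For every layer $j$ and every $0 \leq q<f$, there is a chamber in which a point of order $f$ has a piece of order $q$ in $M_j$.
\item Across the wall of $j<j'$, the profile $\pi^f$ changes by $\pm T(j,j')(\eps_j-\eps_{j'})$, where
\[
T(j,j')=\sum_{\substack{i+l=f+1-(j'-j)\\ l \leq j,\ i \leq d-j'}}\alpha_i\beta_l.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. By symmetry we may assume $d-j>e$. Let $p=f-q$. By convexity, between the wall of $j<j+p$ and the wall of $j<j+p+1$, the layers cheaper than $j$ are exactly $j+1,\ldots,j+p$. There $M_j(i,l)$ occurs in the limit if and only if $l \leq j$ and
\[
\min(p,\ d-i-j) \leq f-i-l.
\]
Since $d-i-j>f-i$, this inequality says that $i+l \leq q$. The pair $(q,0)$ occurs, so the piece has order $q$.

2. At the wall, the layers cheaper than $j$ and $j'$ are the $j'-j-1$ layers between them. Crossing the wall exchanges $j$ and $j'$ in the order of cost. This affects the summand $(i,l)$ exactly when $j,j' \in [l,d-i]$ and $j'-j-1=f-i-l$.
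\end{proof}

Wall crossings can correct any small error in the way the layers are filled.

\begin{proposition}\label{prop:correct}
Let $1 \leq f \leq e$, and let $\xi \in \Z^{d+1}$ have sum zero and entries $O(n^e)$. Then $\xi$ is an integer combination of the vectors $T(j,j')(\eps_j-\eps_{j'})$, with coefficients $O(dn^{e+1})$.
\end{proposition}

\begin{proof}
We use three families of walls:
\begin{align*}
T(j,j+f+1)&=1 &&\text{for } 0 \leq j \leq d-f-1,\\
T(0,j)&=\alpha_{f+1-j} &&\text{for } 1 \leq j \leq f,\\
T(j,j+f)&=\alpha_1+\beta_1=n-2 &&\text{for } 1 \leq j \leq f.
\end{align*}
Using the first family, with coefficients $O(dn^e)$, we reduce to a vector supported on $[0,f]$ with entries $O(dn^e)$. By Lemma \ref{lemma:alpha}, we can then use the second family, with coefficients less than $n$, to make the entries in positions $1,\ldots,f$ divisible by $n-2$. The entry in position $0$ is then also divisible by $n-2$, since the sum is zero. The entries are now $O(dn^{e+1})$.

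What remains is an integer combination, with coefficients $O(dn^e)$, of the vectors
\[
(n-2)(\eps_j-\eps_{j-1})=(n-2)(\eps_j-\eps_{j+f})-(n-2)(\eps_{j-1}-\eps_{j+f})
\]
for $1 \leq j \leq f$. The first term on the right is a vector of the third family. The second is $n-2$ times a vector of the first family.
\end{proof}

\subsection{Filling the layers approximately}

Most points will be placed at the positions
\[
v_c=\begin{cases} c+1/4 & \text{for } 0 \leq c \leq d/2,\\ c-1/4 & \text{for } d/2<c \leq d.\end{cases}
\]
For $c \leq d/2$, the order of cost at $v_c$ is $c,\ c+1,\ c-1,\ c+2,\ c-2,\ldots$, with the numbers outside $[0,d]$ omitted. Let $P_f$ be the square matrix whose column $c$ is $\pi^f(v_c)$. Let $D=(D_0,\ldots,D_d)$, and give $\R^{d+1}$ the norm $\|y\|=\max_j|y_j|/D_j$.

\begin{proposition}\label{prop:approx}
Let $0 \leq f \leq e$ and let $n$ be large. Then:
\begin{enumerate}
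\item Each row of $P_f$ has at most $2e+1$ nonzero entries.
\item The matrix $P_f$ is invertible, and $\|P_f^{-1}\|=O(n^{-f})$.
\item The entry $c$ of $P_f^{-1}D$ is positive, and is $\Omega(n^{-f}D_c)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $M_j(i,l)$ occurs at $v_c$, where $c \leq d/2$, and put $u=f-i-l$. The $u+1$ cheapest integers of $[l,d-i]$ form an interval containing $\max(c,l)$. Therefore $c-u \leq j \leq c+f$. This and its mirror image prove the first statement.

Let $N'=\sum_{i+l=f}\alpha_i\beta_l=\Theta(n^f)$. Write $P_f=N'(Q+E)$, where $Q$ collects the pairs with $i+l=f$ and $E$ collects the others.

We first show that $\|E\|=O(1/n)$. It is enough to check that $\alpha_i\beta_lD_c/D_j=O(n^{f-1})$ in the situation above, when $u \geq 1$. If $j \geq c$, then $D_c/D_j=O(1)$ by Lemma \ref{lemma:sizes}.2, and we are done. Suppose $j=c-p$ with $1 \leq p \leq u$. The $2p$ layers $c-p+1,\ldots,c+p$ are cheaper than $j$. They lie in $[l,d-i]$, because $c+p \leq d/2+e-i$. Hence $2p \leq u$, and
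\[
\alpha_i\beta_lD_c/D_j=O(n^{f-2p}\cdot n^p)=O(n^{f-1}).
\]

Now we study $Q$. Let
\[
\lambda_l=\frac{\alpha_{f-l}\beta_l}{N'}=2^{-f}\binom fl+o(1), \qquad \Lambda_c=\lambda_0+\cdots+\lambda_c.
\]
At $v_c$, the summand $(f-l,l)$ goes to the integer of $[l,l+d-f]$ nearest to $c$. So $Q$ is block diagonal. On $[0,f]$ it is triangular, with $Q_{cc}=\Lambda_c$ and $Q_{jc}=\lambda_j$ for $j>c$. On $[d-f,d]$ it has the mirror form, and in between it is the identity. The triangular blocks have bounded size, their diagonal entries are $\Omega(1)$, and $Q_{jc}D_c/D_j=O(1)$. Thus $\|Q^{-1}\|=O(1)$, and the second statement follows.

Let $z=Q^{-1}D$ and $\Delta_c=D_0+\cdots+D_c$. For $c \leq f$, adding the equations in rows $0,\ldots,c$ gives $\Lambda_c(z_0+\cdots+z_c)=\Delta_c$. So $z_0 \geq D_0$, and
\[
z_c=\frac{D_c\Lambda_{c-1}-\lambda_c\Delta_{c-1}}{\Lambda_c\Lambda_{c-1}} \qquad\text{for } 1 \leq c \leq f.
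\]
By Lemma \ref{lemma:sizes}.3 we have $D_{j+1}/D_j \geq \frac32\lambda_{j+1}/\lambda_j$ for $j<f$. Hence $\lambda_cD_j \leq \frac23D_c\lambda_j$ for $j<c \leq f$, and summing over $j$ gives $z_c \geq D_c/3$. The same bound holds in the other two blocks. Since $\|(Q+E)^{-1}D-z\|=O(1/n)$, the third statement follows.
\end{proof}

\subsection{Filling the layers exactly}

\begin{proof}[Proof of Theorem \ref{th:many}]
By Lemma \ref{lemma:reduce}, we must show that general points of orders at most $e$, with volume $\dim S_d+x$ and $0 \leq x<N_e$, span $S_d$. Suppose there are $r_g$ points of order $g$, and let $\theta_g=r_gN_g/\dim S_d$. Choose an order $f$ with $\theta_f \geq 1/m$.

If $f=0$, the family contains $\Omega(n^{2e+2})$ lines. Then Proposition \ref{prop:span}.2 applies to $S_d$ itself, with $\sigma=O(n^e)$. So assume $f \geq 1$. We will assign a position to each point. The \emph{load} of a set of points is the sum of their profiles.

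\medskip
\noindent\emph{Step 1: a reserve.}
Place $R=\lceil dn^{e+3/2}\rceil$ points of order $f$ in every chamber. Their volume is $O(d^3n^{2e+3/2})$. By Lemma \ref{lemma:sizes}.1 we have enough points to do this, and their load $y$ satisfies $\|y\|=O(n^{-1/2})$.

\medskip
\noindent\emph{Step 2: the other points.}
Consider the vectors
\[
P_f^{-1}(\theta_fD-y) \qquad\text{and}\qquad P_g^{-1}(\theta_gD) \quad\text{for } g \neq f.
\]
Their entries are nonnegative, by Proposition \ref{prop:approx}. Every column of $P_g$ has sum $N_g$, so the entries of each vector add up to the number of points of that order which remain to be placed. Round each entry up or down, preserving these sums, and place the corresponding numbers of points at $v_0,\ldots,v_d$.

Before rounding, the total load is $(1+x/\dim S_d)D$. By Proposition \ref{prop:approx}.1, rounding changes each of its entries by $O(n^e)$. So the total load is
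\[
D+x\eps_0+\xi,
\]
where $\xi \in \Z^{d+1}$ has sum zero and entries $O(n^e)$.

\medskip
\noindent\emph{Step 3: the correction.}
By Proposition \ref{prop:correct}, we can cancel $\xi$ by moving $O(dn^{e+1})$ reserve points across each wall, in the appropriate direction. A chamber has at most two walls, so at least $R/2$ reserve points stay in every chamber. The total load is now exactly $D+x\eps_0$. The points of order $f$ contribute $\theta_fD_j+O(n^e)$ to layer $j$.

\medskip
\noindent\emph{Step 4: spanning a layer.}
We check the hypothesis of Proposition \ref{prop:span}.2 for the pieces in $M_j$. Up to translation, such a piece is determined by a set of pairs $(i,l)$ with $i+l \leq e$. So there are $O(1)$ types, and we may take $\sigma=O(n^e)$.

Let $Y$ be a piece of order $q \geq 1$. For large $n$, pieces of lower order have lower dimension. It is therefore enough to show that their volume exceeds
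\[
\sigma\dim Y+x=O(n^{e+q}).
\]
If $q \leq f$, then by Lemma \ref{lemma:chambers}.1 the layer contains at least $R/2$ pieces of order $q-1$. Their volume is $\Omega(n^{e+q+1/2})$. If $q>f$, we use all the pieces which come from points of order $f$. Their volume is $\Omega(D_j)=\Omega(n^{2e+2})$, while $e+q \leq 2e$.

So for large $n$, general translates of the pieces span every layer. By Section \ref{sec:layers}, general points span $S_d$.
\end{proof}

\section{Fat points in large degree}\label{sec:degree}

In this section we prove Theorem \ref{th:degree}. The case $n=1$ is trivial and the case $n=2$ is Hermite interpolation, so let $n \geq 3$. Now we take $B=\C b$ to be a line and remove the layers one at a time. We first prove the theorem up to an error which does not depend on $d$. We then absorb the error with pieces of order $0$.

\subsection{Some constants}

Let $w=\dim\Sym^eA$ and $N=N_e=\sum_{i \leq e}\dim\Sym^iA$. Write $M_{\geq j}=M_j \oplus\cdots\oplus M_d$, and put
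\[
K=2Nw, \qquad J=d+1-9m^6, \qquad H=\dim M_{\geq J}.
\]
Since $d \geq 400m^{15}$, we have $J>m$. Also $H=\dim S_{d-J}>N$.

\begin{lemma}\label{lemma:constants}
We have $D_j \geq 4mKN$ for $j \leq J+m$, and $D_j \geq 4mNH$ for $j \leq e$.
\end{lemma}

\begin{proof}
For a positive integer $x$, let
\[
F(x)=\dim\Sym^{x-1}A=\prod_{i=1}^{n-2}\Big(1+\frac{x-1}{i}\Big).
\]
Then $F$ is increasing and $F(x) \geq x$. Comparing factors shows that $F(x)F(y) \leq F(xy)$. We have $w=F(m)$ and $N \leq mw \leq F(m^2)$, so $4mKN \leq F(8m^6)$. Also $H \leq 9m^6F(9m^6) \leq F(81m^{12})$, so $4mNH \leq F(324m^{15})$. Both claims now follow from $D_j=F(d-j+1)$.
\end{proof}

\subsection{Removing a layer}

A piece of order $i$ in $M_j$ now has the form $b^ja^{d-j-i}\,\Sym^iA$. We may therefore take $\sigma=N$ in Proposition \ref{prop:span}.1, which gives:
\begin{equation}\label{eq:slack}
\text{general pieces in $M_j$ of volume at most $D_j-Nw$ are independent.}
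\end{equation}

\begin{definition}
A \emph{configuration at level $j$}, where $j \leq J$, is a family of subspaces of $M_{\geq j}$ of two kinds. A \emph{free point} is the projection of a general point of order at most $e$. An \emph{attached point} is a sum of pieces of orders $i,i-1,\ldots$ in the layers $j,j+1,\ldots$, all with the same general $a \in A$. Here $i \leq e$, and the last piece has order $0$ or $1$. Different points are chosen independently.

Let $L_c$ be the volume of the pieces in $M_c$. The configuration is \emph{light} if $L_j \leq (1-\frac1{4m})D_j$.
\end{definition}

At level $j$ we have $L_c=0$ for $c>j+e$. For $j \leq c \leq j+e$ we have $L_{c+1} \leq \frac{e}{n-2+e}L_c$, and also $D_{c+1} \geq \frac{2e}{n-2+2e}D_c$ because $d-c \geq 2e$. It follows that
\begin{equation}\label{eq:decay}
\frac{L_{c+1}}{D_{c+1}} \leq \Big(1-\frac1{2m}\Big)\frac{L_c}{D_c}.
\end{equation}

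Suppose $j<J$. Give $M_j$ cost $1$ and the later layers cost $0$. This degeneration fixes the attached points. By Proposition \ref{prop:limit}, we can treat each free point of order $f$ in any of three ways, by choosing its slope $s$.
\begin{itemize}
\item \emph{Keep} it, with $s=0$. It becomes a free point at level $j+1$.
\item \emph{Attach} it, with $s=2$. It becomes pieces of orders $f,\ldots,0$ in the layers $j,\ldots,j+f$.
\item \emph{Shave} it, with $s=1/(f+\frac12)$. It becomes a line in $M_j$, together with pieces of orders $f,\ldots,1$ in the layers $j+1,\ldots,j+f$.
\end{itemize}
The limit consists of some pieces in $M_j$ and a configuration at level $j+1$. If both parts are independent, then so is the original configuration. The same is true for spanning. This is the differential Horace lemma of \cite{AH00}, in the case that we need.

\begin{lemma}\label{lemma:step}
For a light configuration at level $j<J$, one of the following holds.
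\begin{enumerate}
\item We can attach some free points and shave fewer than $K$ others, so that $M_j$ is the direct sum of its pieces and the resulting configuration at level $j+1$ is light.
\item The configuration is independent, and its volume is less than $\dim M_{\geq j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:constants}, we begin with $L_j \leq D_j-Nw$. Attach free points one at a time, for as long as this inequality can be maintained. The pieces in $M_j$ are then independent by \eqref{eq:slack}.

Suppose that at least $K$ free points remain. Then $D_j-L_j<Nw+w \leq K$. Shave exactly $D_j-L_j$ points and keep the rest. The new lines complete the sum to $M_j$. By \eqref{eq:decay} and Lemma \ref{lemma:constants}, the volume of the pieces in $M_{j+1}$ is at most
\[
\Big(1-\frac1{2m}\Big)D_{j+1}+Kw \leq \Big(1-\frac1{4m}\Big)D_{j+1}.
\]
So the first statement holds.

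Now suppose that fewer than $K$ free points remain. Their volume is less than $KN \leq D_{j+1}/(4m)$, so by \eqref{eq:decay} the total volume is less than $\dim M_{\geq j}$. Keep these points, and attach them all at level $j+1$. The displayed estimate shows that the result is light. By \eqref{eq:decay}, we then have $L_c \leq (1-\frac1{4m})D_c \leq D_c-Nw$ for $j<c \leq j+m$. There are no free points left, so \eqref{eq:slack} shows that the configuration is independent.
\end{proof}

\begin{proposition}\label{prop:error}
A light configuration at level $j \leq J$ is independent if its volume is less than $\dim M_{\geq j}-H$. It spans $M_{\geq j}$ if its volume is at least $\dim M_{\geq j}+NH$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemma:step} repeatedly. Its first alternative lowers the volume and the dimension by the same amount.

Under the first hypothesis we cannot reach level $J$, since the volume would be negative there. So the second alternative occurs at some level, and the configuration is independent.

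Under the second hypothesis that alternative never occurs. We reach level $J$ with volume at least $H+NH$. By \eqref{eq:decay} the attached points have volume at most $H$, so there are at least $H$ free points. Each contains the projection of a general $d$th power, so they span $M_{\geq J}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:degree}]
Take a family as in Lemma \ref{lemma:reduce}, of volume $\dim S_d+x$ with $0 \leq x<N$. It is a light configuration at level $0$. When we apply Lemma \ref{lemma:step} repeatedly, only the first alternative can occur.

At level $0$ we attach at least $(D_0-K)/w \geq D_0/(2w)$ points. So for some $f \leq e$, the number $\mu$ of those points which have order $f$ satisfies
\[
\mu \geq \frac{D_0}{2mw} \geq 2H>H+x,
\]
by Lemma \ref{lemma:constants}. If $f=0$, the other points of the original family are independent by Proposition \ref{prop:error}, and these $\mu$ general lines complete their sum to $S_d$.

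If $f \geq 1$, stop at level $f$. We have a light configuration of volume $\dim M_{\geq f}+x$, and we must show that it spans. Each of our $\mu$ points has been reduced to a single general line in $M_f$. Let $U$ be the sum of the other members of the configuration. They are independent by Proposition \ref{prop:error}, so $U$ has codimension $\mu-x$ in $M_{\geq f}$.

The projection of these other members to $M_{\geq f+1}$ is a light configuration, by \eqref{eq:decay}. Its volume is
\[
\dim M_{\geq f}+x-L_f \ \geq\ \dim M_{\geq f+1}+\frac{D_f}{4m} \ \geq\ \dim M_{\geq f+1}+NH.
\]
So it spans, and $U+M_f=M_{\geq f}$. Thus $U \cap M_f$ has codimension $\mu-x$ in $M_f$. The $\mu$ lines are general and are chosen independently of $U$, so they complete $U$ to $M_{\geq f}$.
\end{proof}

\section{Hilbert series}\label{sec:hilbert}

We now translate back to power ideals. We may assume that $n_0(m)$ increases with $m$. For a power series $p(q)$, let $[p(q)]$ be its truncation just before the first nonpositive coefficient.

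\begin{theorem}\label{th:hilbert}
Let $I=\langle h_1^{k_1},\ldots,h_r^{k_r}\rangle$, where the linear forms $h_i$ are general and all $k_i \geq k \geq 2$.
\begin{enumerate}
\item If $n \geq n_0(k-1)$, then \eqref{eq:expected} holds in every degree $d \leq 2k-2$.
\item Fix $j \geq 0$. For all but finitely many pairs $(n,k)$ with $k \geq j+2$, formula \eqref{eq:expected} holds in degree $k+j$, for all $r$ and all such exponents.
\end{enumerate}
\end{theorem}

\begin{proof}
Degrees $d<k$ are trivial, and generators with $k_i>d$ play no role in degree $d$. For the others, $h_i^{k_i}S_{d-k_i}$ is a point of multiplicity at most $m=d-k+1$. The inequality $d \geq 2m$ is equivalent to $d \leq 2k-2$. Now apply Theorems \ref{th:many} and \ref{th:degree}.
\end{proof}

The right side of \eqref{eq:expected} is a lower bound for any ideal with generators of these degrees. So by semicontinuity, Theorem \ref{th:hilbert} also holds for general forms of degrees $k_1,\ldots,k_r$.

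\begin{corollary}\label{cor:series}
Let $k \geq 2$, $n \geq n_0(k-1)$, and $r \geq \dim S_{2k-2}/\dim S_{k-2}$. For general linear forms $h_1,\ldots,h_r$,
\[
\Hilb\big(S/\langle h_1^k,\ldots,h_r^k\rangle;q\big)=\left[\frac{(1-q^k)^r}{(1-q)^n}\right].
\]
\end{corollary}

\begin{proof}
For $d<2k$, the coefficient of $q^d$ in the untruncated series is $\dim S_d-r\dim S_{d-k}$. By hypothesis this is nonpositive for $d=2k-2$. Now use Theorem \ref{th:hilbert}.1, together with the fact that the quotient stays zero once it vanishes in some degree.
\end{proof}

Only the values $r \leq \dim S_k$ are of interest. As $n \to \infty$, the proportion of them not covered by Corollary \ref{cor:series} tends to $1/\binom{2k-2}{k}$.

\section{Future directions}\label{sec:future}

We end with some problems that our methods leave unsolved.

\begin{itemize}
\item
Does Theorem \ref{th:many} hold for $d=2m-1$? In that degree the small pieces in a layer have volume of the same order as the bound of Lemma \ref{lemma:stationary}, so Step 4 of our proof fails. For double points this is the case of cubics, settled in \cite{AH95}.
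\item
Find the exceptions in Corollary \ref{cor:finite} for $m=3$. How fast must $n_0(m)$ grow?
\item
We have not tried to optimize the exponent $15$. Is there a bound which is linear in $m$ and independent of $n$?
\item
Does the Fr\"oberg--Iarrobino formula hold in each fixed degree $d \geq 2k$ when $n$ is large? In this range one must account for the Koszul relations among the generators.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AH95} J. Alexander and A. Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. \textbf{4} (1995), 201--222.

\bibitem{AH00} J. Alexander and A. Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. \textbf{140} (2000), 303--325.

\bibitem{AP} F. Ardila and A. Postnikov, \emph{Combinatorics and geometry of power ideals}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4357--4384. Correction, \textbf{367} (2015), 3759--3762.

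\bibitem{Ba} E. Ballico, \emph{On the non-defectivity of Segre--Veronese embeddings}, Math. Z. \textbf{308} (2024).

\bibitem{BBCS} E. Ballico, M. C. Brambilla, F. Caruso and M. Sala, \emph{Postulation of general quintuple fat point schemes in $\P^3$}, J. Algebra \textbf{363} (2012), 113--139.

\bibitem{BC} A. T. Blomenhofer and A. Casarotti, \emph{Nondefectivity of invariant secant varieties}, arXiv:2312.12335.

\bibitem{BDL} M. Boij, E. Dannetun and S. Lundqvist, \emph{Independence of generic forms and the Fr\"oberg conjecture}, arXiv:2605.03872.

\bibitem{BL} M. Boij and S. Lundqvist, \emph{On the Hilbert series of ideals generated by powers of general linear forms}, arXiv:2608.22823.

\bibitem{Ch} K. A. Chandler, \emph{The geometric interpretation of Fr\"oberg--Iarrobino conjectures on infinitesimal neighbourhoods of points in projective space}, J. Algebra \textbf{286} (2005), 421--455.

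\bibitem{Dr} J. Draisma, \emph{A tropical approach to secant dimensions}, J. Pure Appl. Algebra \textbf{212} (2008), 349--363.

\bibitem{DJ} M. Dumnicki and W. Jarnicki, \emph{New effective bounds on the dimension of a linear system in $\P^2$}, J. Symbolic Comput. \textbf{42} (2007), 621--635.

\bibitem{EI} J. Emsalem and A. Iarrobino, \emph{Inverse system of a symbolic power I}, J. Algebra \textbf{174} (1995), 1080--1090.

\bibitem{Ev} L. \'Evain, \emph{Computing limit linear series with infinitesimal methods}, Ann. Inst. Fourier \textbf{57} (2007), 1947--1974.

\bibitem{Fr} R. Fr\"oberg, \emph{An inequality for Hilbert series of graded algebras}, Math. Scand. \textbf{56} (1985), 117--144.

\bibitem{Ia} A. Iarrobino, \emph{Inverse system of a symbolic power III: thin algebras and fat points}, Compositio Math. \textbf{108} (1997), 319--356.

\bibitem{Ne} G. Nenashev, \emph{A note on Fr\"oberg's conjecture for forms of equal degrees}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 272--276.

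\bibitem{OA1} OpenAI, \emph{Nagata's conjecture for plane curves}, preprint, September 2026.

\bibitem{OA2} OpenAI, \emph{Maximal multipoint Seshadri constants in higher dimensions}, preprint, October 2026.

\bibitem{Ro} J. Ro\'e, \emph{Maximal rank for schemes of small multiplicity by \'Evain's differential Horace method}, Trans. Amer. Math. Soc. \textbf{366} (2014), 857--874.

\bibitem{SX} B. Sturmfels and Z. Xu, \emph{Sagbi bases of Cox--Nagata rings}, J. Eur. Math. Soc. \textbf{12} (2010), 429--459.

\end{thebibliography}

\end{document}
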